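\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\tS}{\widetilde{\Sigma}}
\newcommand{\vep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\sign}{sign}

\title{Doubling minimal surfaces in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed, nondegenerate, unstable minimal surface in a Riemannian manifold of any dimension has an immersed minimal doubling with $N$ catenoidal necks, for all large $N$. Nothing is assumed about symmetries, the size of the Morse index or the normal bundle.
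\end{abstract}

\maketitle

\section{Introduction}

A \emph{doubling} of a closed minimal surface $\Sigma$ in a Riemannian manifold $(M^n,g)$ is a connected minimal surface that resembles two copies of $\Sigma$ joined by many small catenoids. Doublings give minimal surfaces of bounded area and unbounded genus, and it is a basic problem to decide which $\Sigma$ have them. Kapouleas \cite{Ka11} argued heuristically that instability is the relevant condition, and suggested that the construction should work in great generality.

The first gluing construction of doublings was carried out by Kapouleas and Yang \cite{KY10} for the Clifford torus. Kapouleas \cite{Ka17} then modelled the two sheets on solutions of the Jacobi equation with logarithmic poles, and Kapouleas and McGrath \cite{KM23} reduced the problem in three-manifolds to finding suitable families of such solutions. Other symmetric examples appear in \cite{KMN20,KKMS24,KZ24}. Without symmetry, Chu and Stern \cite{CS25} proved that in a generic closed three-manifold every two-sided embedded minimal surface of index one has embedded doublings, for some sequence of numbers of necks. They expect that the index condition can be relaxed for immersed doublings.

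All of these results concern hypersurfaces. In higher codimension there are variational existence theorems \cite{SU81,CZ26,HC26}, but we know of no general doubling theorem. We consider Kapouleas' problem with no restriction on the ambient dimension.

\begin{ques}\label{ques}
Does every closed, nondegenerate, unstable minimal surface admit doublings, whatever its index and codimension?
\end{ques}

A new difficulty appears when $n\geq4$. Each neck now has an axis, so its weight is a normal vector and not a positive number. Necks with opposite axes attract each other, and the minimization that locates the necks in \cite{CS25} becomes unbounded below. We show that the answer is nevertheless positive.

To state the result, let $\Sigma$ be a closed connected immersed minimal surface with normal bundle $\sN$. The two sheets may form any double cover $\tS\to\Sigma$, connected or not. Let $L=\nabla^*\nabla-P$ be the Jacobi operator of $\tS$. The normal fields on $\tS$ that are odd under the deck transformation are the sections of a bundle $V\to\Sigma$, and $L$ induces an operator $H$ on $V$. Put
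\begin{equation}\label{Gamma}
\Gamma=-\inf\Big\{2\pi\int_\Sigma\ip{f}{H^{-1}f}~:~f\in C^\infty(V),~\|f\|_{L^1}\leq1\Big\}.
\end{equation}

\begin{thm}\label{main}
Let $n\geq3$. Suppose that $L$ has trivial kernel and that $H$ has a negative eigenvalue. Then $0<\Gamma<\infty$, and for every sufficiently large $N$ there is a closed connected immersed minimal surface $S_N$ in $M$ with the following properties.
\begin{enumerate}
\item $S_N$ is obtained from $\tS$ by joining the two sheets with $N$ necks, so that $\chi(S_N)=2\chi(\Sigma)-2N$. After rescaling, the necks converge to catenoids as $N\to\infty$.
\item $S_N$ converges to $2\Sigma$ as a varifold, and to $\Sigma$ in Hausdorff distance.
\item The areas satisfy $2|\Sigma|-|S_N|=e^{-2\Gamma N+o(N)}$.
\end{enumerate}
\end{thm}

For the trivial cover, the hypotheses say exactly that $\Sigma$ is nondegenerate and unstable. So the theorem answers Question \ref{ques}.

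\begin{remark}
With a connected cover, the theorem applies to some strictly stable surfaces. Let $\ell$ be a nontrivial flat real line bundle over a flat torus, and give $\ell\oplus\ell$ the metric $e^{-a|y|^2}dx^2+dy^2$. The zero section has Jacobi operator $\nabla^*\nabla-2a$. For small $a>0$ it is strictly stable, and the hypotheses hold for the cover that trivializes $\ell$.
\end{remark}

We do not claim that $S_N$ is embedded in general, but we have the following consequences. Here generic means comeagre in the $C^\infty$ topology.

\begin{cor}\label{embedded}
Let $M$ be closed and $n\geq5$. For a generic metric in any conformal class, every closed connected unstable embedded minimal surface is a multiplicity two limit of closed connected embedded minimal surfaces.
\end{cor}

\begin{cor}\label{pic}
Let $M$ be closed and not aspherical, with $n\geq4$. A generic metric of positive isotropic curvature on $M$ admits closed orientable immersed minimal surfaces of every sufficiently large genus, with uniformly bounded area and infinitely many distinct images.
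\end{cor}

\subsection{Overview of the proof}
As in \cite{Ka17,KM23}, we glue catenoids to the graphs of $\pm\varphi$, where $\varphi$ is a sum of Green's functions. We then carry out a variational Lyapunov--Schmidt reduction (cf.\ \cite{AB98}), implemented by adding a quadratic penalty to the area. The penalty is tuned so that a mismatch in height between a catenoid and the sheets causes no error at leading order. The leading term of the reduced area is a vector valued version of the interaction energy of Chu and Stern. From \cite{CS25} we also take the idea of maximizing this energy in the overall scale and minimizing it in the other variables.

We minimize under the constraint that the necks are at least $N^{-4}$ apart. The main point (Proposition \ref{separation}) is that the constraint is inactive, even for almost minimizers. The reason is that each weight lines up with the field of the others, so the \emph{length} of the field obeys a maximum principle. A mountain pass argument then finishes the proof. It needs no nondegeneracy of the minimizers, which is why Theorem \ref{main} has no genericity assumption.

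\subsection{Notations}
We always take $N$ large. Constants $c,C>0$ are independent of $N$ and of the parameters of the necks. We write $X=O^*(Y)$ if $|X|\leq N^CY$. Error estimates for functions at distance $r$ from a pole are understood to hold also after applying $r^j\nabla^j$. Euclidean operators carry the subscript $0$, and $\Delta=\operatorname{div}\nabla$.

\section{Preliminaries}

\subsection{The Green's function}
Pulling back $g$ by the normal exponential map, we replace $M$ by a neighbourhood of the zero section of $\sN$. The graph of a small normal field $u$ on $\tS$ has area density
\begin{equation}\label{density}
1+\tfrac12\big(|\nabla u|^2-\ip{Pu}{u}\big)+O\big((|u|+|\nabla u|)^3\big).
\end{equation}
Near $p\in\Sigma$ we label the sheets of $\tS$ by $\pm$, which identifies $V$ with $\sN$. We use normal coordinates $x\in\RR^2$, put $r=|x|$, and trivialize $\sN$ by radial parallel transport. In the resulting chart $(x,y)\in\RR^2\times V_p$ we have $g=g_0+O(|x|+|y|)$.

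Let $K(p,q):V_q\to V_p$ be the kernel of $2\pi H^{-1}$. Then $K(p,q)=K(q,p)^*$, and in the chart at $p$,
\begin{equation}\label{green}
K(x,p)=-(\log r)\,\mathrm{Id}+R(p)+O(r),
\end{equation}
where $R$ is symmetric and continuous in $p$. Indeed, $H(-(\log r)\mathrm{Id})=2\pi\delta_p+O(|\log r|)$, so the remainder is bounded in $W^{2,4}\subset C^1$, and scaled Schauder estimates control its derivatives. In particular $|\nabla K(p,q)|\leq C/d(p,q)$. The same statements hold for $L$.

\subsection{The interaction energy}
For distinct points $p_1,\dots,p_N$ and vectors $v_i\in V_{p_i}$, put $|v|^2=\sum|v_i|^2$ and
\begin{align*}
\varphi_{p,v}&=-\sum_jK(\cdot,p_j)v_j,\qquad \varphi_i=-\sum_{j\neq i}K(p_i,p_j)v_j-R(p_i)v_i,\\
I(p,v)&=\sum_{i\neq j}\ip{v_i}{K(p_i,p_j)v_j}+\sum_i\ip{v_i}{R(p_i)v_i}-\sum_i|v_i|^2\log|v_i|.
\end{align*}
Thus $\varphi_i$ is the regular part of $\varphi_{p,v}$ at $p_i$. For $a>0$,
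\begin{equation}\label{scaling}
I(p,av)=a^2\big(I(p,v)-|v|^2\log a\big).
\end{equation}
Fix $\delta=N^{-4}$ and $\vep=N^{-10}$, and define
$$\sP=\{p~:~d(p_i,p_j)\geq\delta\text{ for }i\neq j\},\qquad\mu_N=\min\{I(p,\theta)~:~p\in\sP,~|\theta|=1\}.$$
The next lemma is a mean field estimate of the kind used in \cite{CS25}. Its lower bound uses Onsager's smearing of charges \cite{On39}.

\begin{lem}\label{meanfield}
We have $0<\Gamma<\infty$ and $\mu_N=-\Gamma N+o(N)$. If $p\in\sP$, $|\theta|=1$ and $I(p,\theta)\leq\mu_N+1$, then $\|\varphi_{p,\theta}\|_{L^1}\geq c\sqrt N$.
\end{lem}

\begin{proof}
Let $e_a$ be orthonormal eigensections for the finitely many negative eigenvalues $\Lambda_a$ of $H$. Testing with $e_a$ gives $\Gamma>0$, and $\Gamma<\infty$ because
\begin{equation}\label{negative}
\int\ip{f}{H^{-1}f}\geq\sum_a\Lambda_a^{-1}\Big(\int\ip{f}{e_a}\Big)^2.
\end{equation}

Fix a smooth $f$ with $\|f\|_{L^1}=1$. Choose the $p_i$ independently with law $|f|\,dA$, and put $\theta_i=N^{-1/2}f(p_i)/|f(p_i)|$. The expectation of $I$ is $2\pi(N-1)\int\ip{f}{H^{-1}f}+O(\log N)$. The expectation of $I^2$ is $O(N^2)$, and the event $p\notin\sP$ has probability $O(N^2\delta^2)$. So this event contributes $o(1)$, and $\limsup\mu_N/N\leq-\Gamma$.

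Conversely, let $p\in\sP$ and $|\theta|=1$. Extend $\theta_i$ radially to $B_\vep(p_i)$, divide by the area of this disc, and let $f$ be the sum of these sections. Then $\|f\|_{L^1}\leq\sqrt N$. Smearing changes the $(i,j)$ interaction by at most $C\vep\delta^{-1}|\theta_i||\theta_j|$, and the $i$-th self-interaction is at most $C|\theta_i|^2\log N$. Since bounded sections may be used in \eqref{Gamma} by approximation,
$$I(p,\theta)\geq2\pi\int\ip{f}{H^{-1}f}-C\log N\geq-\Gamma N-C\log N.$$
If $I(p,\theta)\leq\mu_N+1$, the first inequality and \eqref{negative} give $|\sum_i\ip{\theta_i}{e_a(p_i)}|\geq c\sqrt N$ for some $a$. This sum equals $-\frac{\Lambda_a}{2\pi}\int\ip{\varphi_{p,\theta}}{e_a}$, which proves the last claim.
\end{proof}

From now on we put
$$\tau=2e^{\mu_N},\qquad\rho=\tau^{3/4}.$$
By the lemma, $\log\tau=O(N)$, and any quantity that is $O^*(\tau^a)$ with $a>0$ is exponentially small in $N$.

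\subsection{The catenoid}
For a unit vector $\nu\in V_p$, consider the catenoid $(s,\alpha)\mapsto(\cosh s\,e^{i\alpha},s\nu)$ in $\RR^2\times V_p$. Its normal fields have the form
$$w=w_0\mathbf n+w',\qquad\mathbf n=(-\sech s\,e^{i\alpha},\tanh s\,\nu),\qquad w'\in\nu^\perp\subset V_p.$$
On the end $\pm s>0$ we write $w^\pm=\pm w_0\nu+w'$. Fix an even bump function $\sigma\geq0$, not identically zero and supported in $(-1,1)$. Put $Z=\sigma(s)\cosh^3s\,e^{i\alpha}$, a function with values in $\RR^2$, and define
$$Jw=\Big(-(\partial_s^2+\partial_\alpha^2+2\sech^2s)w_0+Z\cdot\int Zw_0\,ds\,d\alpha\Big)\mathbf n-(\partial_s^2+\partial_\alpha^2)w'.$$
This is the Jacobi operator in the cylindrical metric, plus a term of rank two. For $e\in V_p$, with component $e^\perp$ orthogonal to $\nu$, the fields
$$T_e=\ip e\nu\tanh s\,\mathbf n+e^\perp,\qquad D_e=\ip e\nu(s\tanh s-1)\mathbf n+se^\perp$$
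lie in the kernel of $J$. As functions of $|s|$ they satisfy $T_e^+=T_e^-=e+O(e^{-2|s|}|e|)$ and $D_e^\pm=\pm|s|e+O(|e|)$.

\begin{lem}\label{catenoid}
Let $T\geq2$, and let $h$ be supported in $|s|\leq T$ with $\|h\|_{C^{0,1/2}}\leq1$. There is a solution of $Jw=h$, depending linearly on $h$, whose local $C^{2,1/2}$ norms are at most $CT^2(1+|s|)$. For $|s|\geq T$ it satisfies, in these norms,
$$w^\pm=a^\pm+\beta^\pm|s|+O\big(T^2e^{-(|s|-T)/2}\big),\qquad|a^\pm|+|\beta^\pm|\leq CT^2.$$
\end{lem}

\begin{proof}
For the $\alpha$-average of $h$ we solve the ordinary differential equation with zero Cauchy data at $s=0$. Variation of parameters with $T_e$ and $D_e$ gives the stated bounds.

On fields of zero $\alpha$-average, $J$ is bounded below by a positive constant. This is clear except on the first Fourier modes of $w_0$. There the operator $-\partial_s^2+1-2\sech^2s$ has essential spectrum $[1,\infty)$ and ground state $\sech s$ with eigenvalue zero. The term involving $Z$ is nonnegative, and is positive on this ground state, so the lower bound follows. We therefore obtain a solution with $L^2$ norm at most $C\sqrt T$. For $|s|\geq T$, the integrable function $Y(s)=\int|w|^2d\alpha$ satisfies
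$$Y''\geq(2-4\sech^2s)Y\geq Y,$$
so it decays like $e^{-(|s|-T)}$. Schauder estimates complete the proof.
\end{proof}

\subsection{The initial surfaces}
Let $\sZ$ be the manifold of parameters $\zeta=(p,v)$ with
$$d(p_i,p_j)>2\delta\quad(i\neq j),\qquad\tau/N<|v_i|<3\tau.$$
Write $\tau_i=|v_i|$ and $\varphi=\varphi_{p,v}$. By \eqref{green}, on $B_\delta(p_i)$ we have
\begin{equation}\label{phi}
\varphi=v_i\log\frac{2r}{\tau_i}+m_i+O^*(\tau r),\qquad m_i:=\varphi_i-v_i\log\frac2{\tau_i}=O^*(\tau).
\end{equation}
Fix a smooth function $\varpi$ with $\varpi=0$ on $(-\infty,1]$ and $\varpi=1$ on $[2,\infty)$. Near each $p_i$ put $\gamma_a=\varpi(r/\tau^a)$ and $\gamma=\gamma_{3/4}$. The number $\kappa=\int|\nabla_0\gamma|^2dx$ does not depend on $N$.

We define a surface $S_\zeta$ as follows. Outside the discs $B_{2\rho}(p_i)$ it is the graph over $\tS$ of the odd field $\varphi$. Over $B_\rho(p_i)$ it is the catenoid $(\tau_i\cosh s\,e^{i\alpha},sv_i)$. Over $\rho\leq r\leq2\rho$ it consists of the graphs of $\pm u_i$, where
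\begin{equation}\label{annulus}
u_i=(1-\gamma)v_i\arccosh\frac r{\tau_i}+\gamma\varphi=v_i\log\frac{2r}{\tau_i}+\gamma m_i+O^*(\tau^{3/2}).
\end{equation}

\subsection{A penalized area}
Let $S$ be a small perturbation of $S_\zeta$. Over the annulus $\rho\leq r\leq2\rho$ around $p_i$ it consists of two graphs $u^\pm$, and we set
$$b_i(S)=\frac1{2\kappa}\Big(\int\nabla_0(u^+-u^-)\cdot\nabla_0\gamma\,dx-4\pi v_i\Big)\in V_{p_i}.$$
Next let $z=\ip y{v_i}/\tau_i^2$. For $|z|<1$, the level curve of $z$ on the part of $S$ near the $i$-th waist projects to the boundary of a domain $\Omega_z\subset\RR^2$. We set
$$q_i(S)=\tau_i^{-2}\int\sigma(z)\int_{\Omega_z}x\,dx\,dz\in\RR^2.$$
Up to a constant, both quantities are integrals over parts of $S$ of two-forms that depend smoothly on $(p_i,v_i)$. Their lengths do not depend on the labelling of the sheets. Define
$$\sA_\zeta(S)=|S|-\kappa\sum_i|b_i(S)|^2+\frac12\sum_i|q_i(S)|^2.$$
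If $S$ is critical for $\sA_\zeta$ and all $b_i$ and $q_i$ vanish, then $S$ is minimal. By \eqref{annulus} and the symmetry of the catenoid,
\begin{equation}\label{bq}
b_i(S_\zeta)=m_i+O^*(\tau^{3/2}),\qquad q_i(S_\zeta)=0.
\end{equation}
At $S_\zeta$, the first variation of $q_i$ in a Euclidean normal direction $w$ is $-\int Zw_0\,ds\,d\alpha$.

\section{Analysis in H\"older spaces}

Extend $r$ from the discs $B_{\delta/2}(p_i)$ to a smooth function that is comparable to $\delta$ elsewhere, with $|\nabla^jr|\leq C_jr^{1-j}$. We give $S_\zeta$ the metric $\hat g=r^{-2}g$, in which the necks are almost standard cylinders of length $O(N)$. This metric has uniformly bounded geometry and area $O^*(1)$. We write $\|\cdot\|_j$ for its $C^{j,1/2}$ norm.

We perturb $S_\zeta$ in the following directions. Where $r\geq\rho/2$ we add vectors in the fibres of $\sN$. On the $i$-th neck we add $w_0\hat{\mathbf n}+w'$ in the chart, where $\nu=v_i/\tau_i$, $w'\perp\nu$ and
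$$\hat{\mathbf n}=\big(1-\varpi(4r/\rho)\big)\mathbf n+\varpi(4r/\rho)\sign(s)\,\nu.$$
We declare $\hat{\mathbf n}$ to have length one. The two descriptions agree for $r\geq\rho/2$, where the added vector is $w^\pm$. Denote the perturbed surface by $S_\zeta+w$, and let $\sG(w)$ be the $L^2(\hat g)$ gradient of $w\mapsto\sA_\zeta(S_\zeta+w)$. Put $\sL=D\sG(0)$.

The function $b_i$ is affine in $w$, with linear part
$$\dot b_i(w)=-\frac1{2\kappa}\int(w^+-w^-)\Delta_0\gamma\,dx.$$
So the contribution of $-\kappa|b_i|^2$ to $\sG$ on the sheet $\pm$ is $\pm b_i\,r^2\Delta_0\gamma$, up to a factor $1+O^*(\tau^{1/4})$ coming from the area form.

\begin{lem}\label{estimates}
The following hold uniformly for $\zeta\in\sZ$.
\begin{enumerate}
\item $\|\sG(0)\|_0=O^*(\tau^{5/4})$.
\item If $\|w\|_2\leq\tau^{9/8}$, then $D\sG(w)-\sL:C^{2,1/2}\to C^{0,1/2}$ has norm $O^*(\tau^{1/8})$.
\item Up to operators with coefficients $O^*(\tau^{1/4})$, we have
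$$\sL w=\begin{cases}Jw\pm\dot b_i(w)\,r^2\Delta_0\gamma&\text{where }r\leq\tau^{1/4}\text{ near }p_i,\\ r^2Lw&\text{where }r\geq2\rho.\end{cases}$$
\end{enumerate}
\end{lem}

\begin{proof}
Consider a $\hat g$-ball of unit size on which $r$ is comparable to $r_0$, and dilate the ambient space by $1/r_0$. The contribution of the area to $\sG$ is then $r_0Q(w/r_0)$, where $Q$ is a quasilinear operator. It depends smoothly, with uniform bounds, on the dilated metric, the dilated surface and the directions of perturbation. Likewise $q_i/\tau_i$ is a smooth function of $w/\tau_i$. Since $r_0\geq c\tau/N$ and $b_i$ is affine, this proves (2).

For $r\leq\tau^{1/4}$ the dilated metric is within $O^*(r)$ of the Euclidean one. For $r\geq\rho/4$ the dilated surface is within $O^*(\tau/r)=O^*(\tau^{1/4})$ of $\tS$. On the overlap of these regions it is equally close to the catenoid, and $\hat{\mathbf n}$ is equally close to $\mathbf n$. By \eqref{bq}, the Hessian of $\frac12|q_i|^2$ is the rank two term of $J$. This proves (3).

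For (1) there are three regions.
\begin{itemize}
\item $r\leq\rho$. The catenoid is minimal for $g_0$ and $q_i=0$. So $\sG(0)=O^*(r^2)=O^*(\tau^{3/2})$.
\item $r\geq2\rho$. Here $H\varphi=0$, so only the quadratic remainder of $Q$ contributes. It is $O^*(\tau^2/r)=O^*(\tau^{5/4})$.
\item $\rho\leq r\leq2\rho$. The area contributes $\mp r^2\Delta_0u_i+O^*(\rho^2+\tau^2/\rho)$. By \eqref{annulus} this is $\mp m_ir^2\Delta_0\gamma+O^*(\tau^{5/4})$. By \eqref{bq}, the penalty cancels the first term up to $O^*(\tau^{5/4})$.\qedhere
\end{itemize}
\end{proof}

\subsection{Inverting the linearized operator}

\begin{prop}\label{inverse}
The operator $\sL:C^{2,1/2}\to C^{0,1/2}$ is invertible, and its inverse has norm $O^*(1)$.
\end{prop}

\begin{proof}
The operator is self-adjoint, and elliptic up to a term of finite rank, so it has index zero. By a Neumann series, it suffices to construct a linear map $h\mapsto w$ such that $\|h\|_0\leq1$ implies
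$$\|w\|_2=O^*(1),\qquad\|\sL w-h\|_0=O^*(\tau^{1/16}).$$
Let $h_i=(1-\gamma_{1/2})h$ on the $i$-th neck, and let $h'=h-\sum h_i$.

We first solve on the necks. Lemma \ref{catenoid}, with $T=O(N)$, gives $W_i$ with $JW_i=h_i$. Since $\dot b_i(D_e)=\frac{2\pi}\kappa e+o(|e|)$, we can add a field $D_e$ to arrange that $\dot b_i(W_i)=0$. Then $W_i=O^*(1)$ for $r\leq\tau^{1/4}$, and
$$W_i^\pm=a_i^\pm+\beta_i^\pm\log r+O^*\big((\tau^{1/2}/r)^{1/2}\big)\qquad(\tau^{1/2}\leq r\leq\tau^{1/4}),$$
with $a_i^\pm,\beta_i^\pm=O^*(1)$.

Next we solve on $\tS$. Let $p_i^\pm$ be the two points over $p_i$, and define $u$ by
$$Lu=r^{-2}h'-2\pi\sum_{i,\pm}\beta_i^\pm\delta_{p_i^\pm}.$$
The field $h'$ is bounded and supported in $r\geq\tau^{1/2}$, where $r^{-2}$ has integral $O^*(1)$. So the bounds on the Green's function and Schauder estimates give $u=O^*(1)$ for $r\geq\rho$, and near $p_i^\pm$,
$$u=\ell_i^\pm+O^*(r/\tau^{1/2})\qquad(\rho\leq r\leq\tau^{1/2}/2).$$
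Here $\ell_i^\pm=d_i^\pm+\beta_i^\pm\log r$ for some $d_i^\pm=O^*(1)$.

To match the constants, choose $e,e'\in V_{p_i}$ with $e\pm e'=d_i^\pm-a_i^\pm$. Put
$$\widehat W_i=W_i+T_e\pm\gamma e',$$
where the last term is vertical and the sign is that of the sheet. We have $\dot b_i(T_e)=0$ and $\dot b_i(\pm\gamma e')=e'$. Also $J(\pm\gamma e')=\mp e'r^2\Delta_0\gamma+O^*(\tau^{1/4})$. So Lemma \ref{estimates}(3) gives $\sL\widehat W_i=h_i+O^*(\tau^{1/4})$ for $r\leq\tau^{1/4}$.

Finally, let $w=\widehat W_i$ for $r\leq\tau^{5/8}$ and $w=u$ for $r\geq2\tau^{3/8}$. In between, let
$$w=\ell_i^\pm+(1-\gamma_{3/8})(\widehat W_i^\pm-\ell_i^\pm)+\gamma_{5/8}(u-\ell_i^\pm).$$
In this intermediate region $\sL$ is within $O^*(\tau^{1/4})$ of $-r^2\Delta_0$, which annihilates $\ell_i^\pm$. So $\sL w-h$ is $O^*(\tau^{1/4})$, apart from terms in which a cut-off function is differentiated. Where $\nabla\gamma_{3/8}\neq0$ we have $\widehat W_i^\pm-\ell_i^\pm=O^*(\tau^{1/16})$. Where $\nabla\gamma_{5/8}\neq0$ we have $u-\ell_i^\pm=O^*(\tau^{1/8})$. This gives the required estimate.
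\end{proof}

\section{Approximate solutions}

\subsection{The reduced area}
By Lemma \ref{estimates} and Proposition \ref{inverse}, the map $w\mapsto w-\sL^{-1}\sG(w)$ is a contraction of the ball $\|w\|_2\leq\tau^{9/8}$. So $\sG$ has a unique zero $w_\zeta$ in this ball. It is smooth, $D\sG(w_\zeta)$ is invertible, and
\begin{equation}\label{w}
\|w_\zeta\|_2=O^*(\tau^{5/4}).
\end{equation}
As $\sA_\zeta$ does not depend on parametrizations, $\widehat S_\zeta=S_\zeta+w_\zeta$ is critical for $\sA_\zeta$ under all variations. Put $\sE(\zeta)=\sA_\zeta(\widehat S_\zeta)$.

\begin{lem}\label{reduction}
The function $\sE$ is smooth on $\sZ$, and $\widehat S_\zeta$ is minimal whenever $d\sE(\zeta)=0$. Moreover,
\begin{equation}\label{radial}
\sum_iv_i\cdot\partial_{v_i}\sE=4\pi\sum_i\ip{v_i}{m_i}+O^*(\tau^{9/4}).
\end{equation}
\end{lem}

\begin{proof}
Fix $\zeta_0$, and regard the functionals $\sA_\zeta$ for $\zeta$ near $\zeta_0$ as functions on perturbations of $S_{\zeta_0}$. The implicit function theorem gives a smooth family of critical points through $\widehat S_{\zeta_0}$. By \eqref{w} and continuity, these are perturbations of $S_\zeta$ of norm less than $\tau^{9/8}$, so they are the surfaces $\widehat S_\zeta$. Hence $\sE$ is smooth. Since $\widehat S_\zeta$ is critical,
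\begin{equation}\label{envelope}
d\sE=\sum_i\big(-2\kappa\ip{b_i}{\partial_\zeta b_i}+\ip{q_i}{\partial_\zeta q_i}\big),
\end{equation}
where the derivatives are taken with the surface held fixed.

For a fixed surface, $(b_i,q_i)$ depends only on $(v_i,p_i)$. We use frames that are parallel as $p_i$ moves. By definition $\partial_{v_i}b_i=-\frac{2\pi}\kappa\mathrm{Id}$. Moving $p_i$ at unit speed translates the chart, up to terms vanishing at its origin. It changes $u^\pm$ on the annulus at the rate $O^*(\tau/\rho)$, so $\partial_{p_i}b_i=O^*(\tau^{1/4})$.

After dilation by $1/\tau_i$, the waist of $\widehat S_\zeta$ is within $O^*(\tau^{1/4})$ of the catenoid. On the catenoid, $q_i$ remains zero when $v_i$ varies, by the symmetry $x\mapsto-x$. A horizontal translation by $a$ changes $q_i$ by $\kappa'a$, where $\kappa'=\pi\int\sigma(s)\cosh^2s\,ds>0$. Therefore
$$\frac{\partial(b_i,q_i)}{\partial(v_i,p_i)}=-\begin{pmatrix}2\pi/\kappa&0\\0&\kappa'\end{pmatrix}+O^*(\tau^{1/4}).$$
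This matrix is invertible, so $d\sE=0$ forces all $b_i$ and $q_i$ to vanish, and then $\widehat S_\zeta$ is minimal. Finally, \eqref{bq} and \eqref{w} give $b_i=m_i+O^*(\tau^{5/4})$ and $q_i=O^*(\tau^{5/4})$. Substituting in \eqref{envelope} gives \eqref{radial}.
\end{proof}

\begin{prop}\label{expansion}
We have
$$\sE(\zeta)=2|\Sigma|+\sum_i\big(2\pi\ip{v_i}{m_i}-\pi\tau_i^2\big)+O^*(\tau^{9/4}).$$
\end{prop}

\begin{proof}
By Lemma \ref{estimates} and \eqref{w}, $\sE(\zeta)=\sA_\zeta(S_\zeta)+O^*(\tau^{5/2})$. In each region we compute the area of $S_\zeta$ minus twice the area of the corresponding part of $\Sigma$. For $r\leq2\rho$ we may use the Euclidean metric, at the cost of $O^*(\rho^3)=O^*(\tau^{9/4})$.
\begin{itemize}
\item $r\geq2\rho$. The cubic term in \eqref{density} contributes $O^*(\tau^3/\rho)=O^*(\tau^{9/4})$. As $H\varphi=0$, integration by parts and \eqref{phi} turn the quadratic term into
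$$-\sum_i\int_{\partial B_{2\rho}(p_i)}\ip\varphi{\nabla_r\varphi}=-2\pi\sum_i\Big(\tau_i^2\log\frac{4\rho}{\tau_i}+\ip{v_i}{m_i}\Big)+O^*(\tau^2\rho).$$
\item $\rho\leq r\leq2\rho$. Up to $O^*(\tau^{5/2})$, the contribution is $\int|\nabla_0u_i|^2dx$. By \eqref{annulus}, this is
$$2\pi\tau_i^2\log2+4\pi\ip{v_i}{m_i}+\kappa|m_i|^2+O^*(\tau^{5/2}).$$
\item $r\leq\rho$. The catenoid has area $2\pi\tau_i^2(s+\sinh s\cosh s)$, where $\cosh s=\rho/\tau_i$. So the contribution is
$$2\pi\tau_i^2\log\frac{2\rho}{\tau_i}-\pi\tau_i^2+O^*(\tau^{5/2}).$$
\end{itemize}
The logarithms cancel in the sum. By \eqref{bq}, the penalty cancels the terms $\kappa|m_i|^2$ up to $O^*(\tau^{5/2})$.
\end{proof}

\subsection{Placing the necks}
We now show that almost minimizers of $I$ have neither vanishing weights nor colliding points.

\begin{prop}\label{separation}
Let $p\in\sP$, $|\theta|=1$ and $I(p,\theta)\leq\mu_N+N^{-2}$. Then for all $i\neq j$,
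$$|\theta_i|\geq\frac c{\sqrt N\log N},\qquad d(p_i,p_j)>2\delta.$$
\end{prop}

\begin{proof}
Fix $i$, and let $\psi=-\sum_{j\neq i}K(\cdot,p_j)\theta_j$ be the field of the other necks. The terms of $I$ that involve the $i$-th neck are
\begin{equation}\label{one}
-2\ip{\theta_i}{\psi(p_i)}+\ip{\theta_i}{R(p_i)\theta_i}-|\theta_i|^2\log|\theta_i|.
\end{equation}
Since $\sum|\theta_j|\leq\sqrt N$, we have
\begin{equation}\label{sup}
|\psi|\leq C\sqrt N\log N\quad\text{outside }\bigcup_{j\neq i}B_\vep(p_j).
\end{equation}
Call $x\in\Sigma$ \emph{free} if $d(x,p_j)\geq\delta$ for all $j\neq i$. We may move $p_i$ to any free point without leaving $\sP$.

\smallskip
\emph{The weights.} By Lemma \ref{meanfield}, $\|\psi\|_{L^1}\geq c\sqrt N$. The points that are not free have area at most $CN\delta^2$, and $\|\psi\|_{L^2}\leq C\sqrt N$. So some free $x$ has $|\psi(x)|\geq c_0\sqrt N$.

Let $a=c_1N^{-1/2}$, with $c_1$ to be chosen. We may assume that $|\theta_i|\leq a$. Replace $(p_i,\theta_i)$ by $(x,a\psi(x)/|\psi(x)|)$, and call the result $(p',\theta')$. Then $1\leq|\theta'|^2\leq1+a^2$, so \eqref{scaling} gives $I(p',\theta')\geq\mu_N-CNa^2$. On the other hand, \eqref{one} and \eqref{sup} give
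$$I(p',\theta')\leq\mu_N+C|\theta_i|\sqrt N\log N-2c_0c_1+o(1).$$
Hence $C|\theta_i|\sqrt N\log N\geq2c_0c_1-Cc_1^2-o(1)$. Taking $c_1$ small proves the first assertion.

\smallskip
\emph{Alignment.} The second assertion concerns only $p$, so we may assume that $\theta$ minimizes $I(p,\cdot)$ on the unit sphere. We have
$$\partial_{\theta_j}I=-2\varphi_j-(2\log|\theta_j|+1)\theta_j,$$
and by \eqref{scaling} this equals $(2I-1)\theta_j$ at a critical point on the sphere. Thus
\begin{equation}\label{EL}
\varphi_j=\lambda_j\theta_j,\qquad\lambda_j=-I(p,\theta)-\log|\theta_j|\geq\Gamma N/2.
\end{equation}
As $|\varphi_j|\leq C\sqrt N\log N$, it follows that $|\theta_j|\leq CN^{-1/2}\log N$ for all $j$.

Now let $j\neq i$, and let $r_j$ be the distance from $p_j$. Note that $\psi=\varphi_{p,\theta}+K(\cdot,p_i)\theta_i$, and that $|\theta_i|\log N\to0$. So on $\partial B_\vep(p_j)$, equations \eqref{green} and \eqref{EL} give
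$$\psi=(\lambda_j+\log\vep)\theta_j+o(1),\qquad\nabla_{r_j}\psi=\vep^{-1}\theta_j+O(\sqrt N/\delta).$$
By the first assertion, $(\lambda_j+\log\vep)|\theta_j|\to+\infty$ and $\vep^{-1}|\theta_j|\geq N^9$. Therefore
\begin{equation}\label{flux}
\partial_{r_j}|\psi|=(1+o(1))\,\vep^{-1}|\theta_j|\quad\text{on }\partial B_\vep(p_j).
\end{equation}

\smallskip
\emph{The distances.} Suppose that $d(p_i,p_k)\leq2\delta$ for some $k\neq i$. Exchanging the indices if necessary, we may assume that $|\theta_i|\leq|\theta_k|$. Since $2N\delta<N^{-2}$, there is a radius $r_*\in[N^{-2},2N^{-2}]$ such that every point of $\partial B_{r_*}(p_k)$ is free. Consider
$$U=|\psi|-\tfrac12|\theta_k|\log r_k+Nr_k^2\quad\text{on}\quad\Omega=\overline{B_{r_*}(p_k)}\setminus\bigcup_{j\neq i}B_\vep(p_j).$$
On $\Omega$ we have $H\psi=0$. So where $\psi\neq0$, Kato's inequality and \eqref{sup} give $\Delta|\psi|\geq-C\sqrt N\log N$. Also $\Delta(U-|\psi|)\geq3N$ on all of $\Omega$. Hence $U$ has no interior maximum where $\psi\neq0$. It has none where $\psi=0$ either, since such a point would also be a maximum of $U-|\psi|$.

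By \eqref{flux}, $U$ increases into $\Omega$ from each inner boundary circle. Indeed, the derivative of $U-|\psi|$ is at least $-\frac12\vep^{-1}|\theta_k|$ on $\partial B_\vep(p_k)$, and is $O(1/\delta)$ on the other circles. So the maximum of $U$ is attained at a free point $x\in\partial B_{r_*}(p_k)$. As $p_i\in\Omega$,
$$|\psi(x)|-|\psi(p_i)|\geq\tfrac12|\theta_k|\log\frac{r_*}{2\delta}-4N^{-3}\geq\tfrac12|\theta_k|\log N.$$
Replace $(p_i,\theta_i)$ by $(x,|\theta_i|\psi(x)/|\psi(x)|)$. This preserves $|\theta|=1$, and by \eqref{one} it lowers $I$ by at least
$$|\theta_i||\theta_k|\log N-C|\theta_i|^2\geq\frac c{N\log N}>N^{-2}.$$
This contradicts the definition of $\mu_N$.
\end{proof}

\section{Proof of the main theorem}

It remains to find a critical point of $\sE$. Put $\eta=N^{-2}$ and $\xi(p,\theta)=I(p,\theta)-\mu_N$, and let
$$X=\{(p,\theta)~:~p\in\sP,~|\theta|=1,~\xi<\eta\}.$$
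By Proposition \ref{separation}, $X$ is a manifold without boundary, and $(p,\tau e^t\theta)\in\sZ$ whenever $(p,\theta)\in X$ and $|t|\leq1$. On $X$ we have $\xi\geq0$, the value $0$ is attained, and $\{\xi\leq\eta/4\}$ is compact. Define
$$F(p,\theta,t)=\frac{2|\Sigma|-\sE(p,\tau e^t\theta)}{\pi\tau^2}.$$
For $v=\tau e^t\theta$, equations \eqref{phi} and \eqref{scaling} give
$$\sum_i\ip{v_i}{m_i}=-I(p,v)-|v|^2\log2=-\tau^2e^{2t}(\xi-t).$$
So by Proposition \ref{expansion} and \eqref{radial},
\begin{equation}\label{F}
\big|F-e^{2t}(1+2\xi-2t)\big|\leq\eta^3,\qquad\big|\partial_tF-4e^{2t}(\xi-t)\big|\leq\eta^3.
\end{equation}

\begin{lem}\label{pass}
$F$ has a critical point in $D=\{\xi\leq\eta/4,~|t|\leq2\eta\}$.
\end{lem}

\begin{proof}
We localize the mountain pass argument of \cite{AR73}. Let $F_*$ be the infimum of $\max F$ over paths in $X\times[-1,1]$ from $t=-1$ to $t=1$. It is finite by \eqref{F}. The path on which $(p,\theta)$ is a fixed minimizer of $\xi$ shows that $F_*\leq1+\eta^3$.

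Suppose that the compact set $D$ contains no critical point. Multiply $-\nabla F$ by a nonnegative function that has compact support in $X\times(-1,1)$ and equals one on $D$. The time-one flow of this vector field never increases $F$. It lowers $F$ by at least $2\epsilon_0$ at each point of $D$, for some $\epsilon_0\in(0,\eta^3)$.

Take a path with $\max F<F_*+\epsilon_0$. It has a subpath in $|t|\leq\eta$ that runs from $t=-\eta$ to $t=\eta$. There $e^{2t}(1-2t)\geq1-3\eta^2$, so \eqref{F} gives $\xi\leq2\eta^2\leq\eta/4$ on the subpath. Extend its two ends to $t=\pm1$, keeping $(p,\theta)$ fixed. On these extensions \eqref{F} gives $\sign(t)\,\partial_tF\leq-\eta/3$. So the new path still has $\max F<F_*+\epsilon_0$, and its points outside $D$ satisfy
$$F<F_*+\epsilon_0-\eta^2/3<F_*.$$
Its image under the flow is then a path with $\max F<F_*$, a contradiction.
\end{proof}

The map $(p,\theta,t)\mapsto(p,\tau e^t\theta)$ is a local diffeomorphism, so Lemma \ref{pass} gives a critical point $\zeta$ of $\sE$. By Lemma \ref{reduction}, the surface $S_N=\widehat S_\zeta$ is minimal and its penalty vanishes. It is diffeomorphic to $S_\zeta$. By \eqref{w}, its $i$-th neck dilated by $1/\tau_i$ is within $O^*(\tau^{1/4})$ of a catenoid on compact sets. This proves (1).

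The surface $S_N$ lies within $O^*(\tau)$ of $\Sigma$. Where $r\geq\rho$ it is a graph over $\tS$ with $C^1$ norm $O^*(\tau^{1/4})$, and the rest has area $O^*(\rho^2)$. This proves (2). Since $F=1+O(\eta)$ on $D$,
$$2|\Sigma|-|S_N|=\pi\tau^2\big(1+O(\eta)\big),$$
and (3) follows from Lemma \ref{meanfield}. This completes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{embedded}]
White proved two facts about a generic metric in a conformal class. First, no closed immersed minimal submanifold has a nontrivial Jacobi field \cite[Theorem 2.1 and Section 3]{Wh17}. Second, every simple minimal immersion of a closed manifold is self-transverse \cite{Wh19}. For a connected domain, simple means that some point of the image has exactly one preimage.

By the first fact, Theorem \ref{main} applies with the trivial cover. Since $\Sigma$ is embedded, the normal exponential map is injective near the zero section. The part of $S_N$ over $B_{3\tau_1}(p_1)$ is a small perturbation of a compact piece of a catenoid, so a point on its waist has exactly one preimage. Thus $S_N$ is simple, and hence self-transverse. A self-transverse closed surface in dimension $n\geq5$ is embedded.
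\end{proof}

\begin{proof}[Proof of Corollary \ref{pic}]
As $M$ is not aspherical, there is a nonconstant conformal harmonic map $S^2\to M$ \cite{SU81}. It is a branched cover of a prime one (that is, one which is not a multiple cover), whose domain is $S^2$ or $\mathbb{RP}^2$. For a generic metric, prime closed minimal surfaces have no branch points \cite{Mo06}. So there is a minimal immersion $\Sigma$ of $S^2$, and it is nondegenerate by \cite[Theorem 2.1]{Wh17}.

Under positive isotropic curvature, every nonconstant harmonic two-sphere has energy index at least $(n-3)/2>0$ \cite{MM88}. The energy dominates the area, with equality at conformal maps, so $\Sigma$ is unstable for the area as well. Apply Theorem \ref{main} with the trivial cover. Opposite orientations on the two sheets extend over the necks, so $S_N$ is orientable of genus $N-1$, and $|S_N|<2|\Sigma|$. The image of $S_N$ differs from that of $\Sigma$, because its rescaled necks converge to catenoids. Since these images converge to that of $\Sigma$, infinitely many of them are distinct.
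\end{proof}

\end{document}
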